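\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\MET}{\mathcal M}
\newcommand{\SC}{\operatorname{sc}}
\newcommand{\ric}{\operatorname{ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\const}{\mathrm{const}}

\begin{document}

\title[Singularities of the set of invariant Einstein metrics]{On the singularities of the set of\\ invariant Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G/H$ be a simply connected homogeneous manifold of a compact Lie group $G$. Its invariant Einstein metrics of volume $1$ are the critical points of the scalar curvature on a finite-dimensional manifold. We determine which critical points of finite multiplicity arise in this way. Up to squares of additional variables and a positive factor, they are exactly those given by polynomials with real algebraic coefficients.

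All of them occur for isotropy modules with a simple spectrum, on quotients of products of the groups $SU(2)$ and $SU(3)$ by a torus. Polynomials with algebraic coefficients and a non-isolated critical point occur up to any prescribed order.

It follows that invariant Einstein deformations can be obstructed for the first time at any order, and that the Ricci flow can converge to an Einstein metric at an arbitrarily slow polynomial rate. The finiteness conjecture of B\"ohm, Wang and Ziller is not decided here, but we show that no obstruction of bounded order can prove it.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M=G/H$ be a connected simply connected homogeneous manifold of a compact Lie group $G$, which may be disconnected. Let $\MET_1$ be the space of invariant Riemannian metrics of volume $1$, and $\mathcal E_1\subset\MET_1$ the subset of Einstein metrics. It is the critical set of the scalar curvature $\SC$. B\"ohm, Wang and Ziller \cite{BWZ} proved that $\mathcal E_1$ is compact. They conjectured that it is finite if the isotropy module $\mathfrak g/\mathfrak h$ has a simple spectrum, that is, no two irreducible submodules are equivalent. By compactness this is a local assertion: every point of $\mathcal E_1$ should be isolated.

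For a simple spectrum, Graev \cite{Graev} obtained the compactness from a study of the Einstein equation on the boundary of a Newton polytope. He also bounded the number of isolated complex solutions, counted with multiplicity. Bettiol and Friedman \cite{BF} proved finiteness when the structure constants lie outside a discriminant. These results do not say what an individual solution can look like.

Degenerate solutions do exist; see \cite{LW}. The usual way to study one is to compute the first terms of the obstruction theory of Koiso \cite{Koiso}. The second order obstruction has been evaluated on several homogeneous spaces \cite{BHMW,NS,SS}, and the third order one for negative K\"ahler--Einstein metrics \cite{Nagy}. One might hope that the curvature of a homogeneous space is special enough to restrict the possible degenerations.

We prove that, for critical points of finite multiplicity, the only restriction is arithmetic. Let $f(u_1,\dots,u_m)$ be a polynomial with real algebraic coefficients, having a critical point of finite multiplicity and zero $2$-jet at the origin. Then there are a space $G/H$ with a simple spectrum, a metric $g\in\mathcal E_1$ and coordinates $(u,v)$ on $\MET_1$ centred at $g$ in which
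\[
\SC=\SC(g)\Bigl(1+\varepsilon f(u)+\sum\pm v_i^2\Bigr),\qquad \varepsilon>0 .
\]
Conversely, every critical point of $\SC$ of finite multiplicity, on any $G/H$, has this form (Theorem~\ref{T2}). If the multiplicity of $f$ is infinite, we obtain the same formula with a remainder of any prescribed order (Theorem~\ref{T1}). In our examples $G^0$ is a product of groups $SU(2)$ and $SU(3)$, and $H^0$ is a torus. The singularity is unchanged if one admits all $G^0$-invariant metrics.

We do not prove or disprove the finiteness conjecture: for non-isolated critical points we cannot remove the remainder. Our statements about obstructions concern invariant metrics only.

The model for a result of this kind is Vakil's ``Murphy's law'' for deformation spaces in algebraic geometry \cite{Vakil}. Through \cite{Koiso2}, that law bears on Einstein metrics of negative scalar curvature. We know of no earlier counterpart for compact homogeneous spaces. Our manifolds are torus bundles over products, as in Wang and Ziller \cite{WZ}; see also \cite{KWZ}. The use of a finite extension of the group to make the spectrum simple is taken from the examples in \cite{Graev}.

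In \S\ref{s1} we state the theorems. In \S\ref{s2} we compute the scalar curvature of a torus bundle, and find that each factor $SU(3)/T^2$ of the base contributes a function of one variable with an inflection point. In \S\ref{s3} we show that the choice of the bundle couples these functions by logarithms with arbitrary small positive rational weights. In \S\ref{s4} we choose real weights so that the inflections cancel to any given order. In \S\ref{s5} we correct the weights to rational ones, creating at the same time the required singularity. In \S\S\ref{s6}, \ref{s7} we give applications to Einstein deformations and to the Ricci flow. The Appendix contains a combinatorial lemma.

\section{Invariant metrics and reduced germs}\label{s1}

Denote by $\MET=\MET(G,H)$ the cone of all invariant metrics. Since $M$ is simply connected, $M=G^0/H^0$, and $\MET(G,H)\subset\MET(G^0,H^0)$. On $\MET_1$ we have $\operatorname{grad}\SC=-\ric^0$, where $\ric^0$ is the traceless Ricci tensor \cite[Ch.~4]{Besse}.

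Let $F(u,v)$ be a real analytic function of two groups of variables. Suppose that $F_v=0$ and $\det F_{vv}\ne0$ at some point. Then the equation $F_v=0$ defines $v=v(u)$ near this point, and we say that $F(u,v(u))$ is obtained by \textbf{eliminating} $v$.

At a critical point one can eliminate as many variables as the rank of the Hessian. After subtracting the critical value, this leaves a germ $R(u)$ with zero $2$-jet, the \textbf{reduced germ} of $F$. Its \textbf{multiplicity} is the codimension of the ideal $J$ generated by the partial derivatives of $R$. We need three standard facts; see \cite[\S\S6, 11]{AGV}.
\begin{enumerate}
\item In suitable analytic coordinates, $F=\const+R(u)+\sum\pm v_i^2$.
\item The germ $R$ is unique up to an analytic change of coordinates.\footnote{Start from the form (1). Any other elimination takes place along a graph $v=v(u)$ with $v_i\in J$, and so gives $R+\nabla R^{\top}B\,\nabla R$ for some matrix $B(u)$. This equals $R(u+X\nabla R)$, where $X(u)$ is found by the implicit function theorem. The substitution is invertible because $R$ has zero $2$-jet.} In particular, eliminating some of the variables of $F$ does not change it.
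\item A germ of finite multiplicity $\mu$ is equivalent, by such a change, to every germ with the same $(\mu+1)$-jet (Tougeron).
\end{enumerate}

\begin{theorem}\label{T1}
Let $f\in\RR[u_1,\dots,u_m]$ have algebraic coefficients and no terms of degree $\le2$, and let $k\ge3$. There exist a simply connected compact homogeneous space $G/H$ with a simple spectrum, an Einstein metric $g\in\MET_1(G,H)$ and a rational number $\varepsilon>0$ such that the reduced germ of $\SC/\SC(g)$ at $g$ is
\[
\varepsilon f(u)+O(|u|^{k+1}).
\]
Moreover, $G^0$ is a product of groups $SU(2)$ and $SU(3)$, $H^0$ is a torus, and the reduced germ on $\MET_1(G^0,H^0)$ is the same.
\end{theorem}

\begin{theorem}\label{T2}
Let $f$ be a real analytic germ with zero $2$-jet and finite multiplicity. The following conditions are equivalent:
\begin{itemize}
\item[(a)] a positive multiple of $f$ is the reduced germ of $\SC$ at an invariant Einstein metric on a simply connected compact homogeneous space;
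\item[(b)] the same holds on a space as in Theorem~\ref{T1};
\item[(c)] a positive multiple of $f$ is equivalent to a polynomial with real algebraic coefficients.
\end{itemize}
\end{theorem}

\begin{example}
The germ $u_1^4+a\,u_1^2u_2^2+u_2^4$, $a^2\neq4$, occurs if and only if $a$ is algebraic. Indeed, the $j$-invariant of this binary quartic is a non-constant rational function of $a$ over $\QQ$.
\end{example}

It is convenient to drop the condition on the volume. Fix a basis of $\mathfrak g/\mathfrak h$ and put
\[
\Phi(g)=\SC(g)+\log\det g,\qquad g\in\MET .
\]

\begin{lemma}\label{L1}
The critical points of $\Phi$ are the metrics proportional to Einstein metrics $g\in\MET_1$ with $\SC(g)>0$, suitably scaled. The reduced germ of $\Phi$ at such a point is that of $\dim M\cdot\log\SC$ at $g$.
\end{lemma}

\begin{proof}
For $g\in\MET_1$ we have $\Phi(cg)=\SC(g)/c+\dim M\cdot\log c+\const$. This has a critical point in $c>0$ only if $\SC(g)>0$. It is then the non-degenerate point $c=\SC(g)/\dim M$, and the critical value is $\dim M\cdot\log\SC(g)+\const$.
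\end{proof}

\section{Torus bundles over products of flag manifolds}\label{s2}

Let $G^0=\prod_{\alpha\in A}G_\alpha$, where each $G_\alpha$ is $SU(2)$ or $SU(3)$. In the Lie algebra of $G_\alpha$ consider, respectively,
\[
Z_\alpha=\diag(i,-i),\qquad\text{or}\qquad Z_\alpha=\diag(i,i,-2i),\quad Z'_\alpha=\diag(i,-i,0).
\]
We identify the span of the $Z_\alpha$ with the Euclidean space $\RR^A$, so that they form its standard basis. Let $V\subset\RR^A$ be a subspace defined over $\QQ$, and suppose that the orthogonal projector $\Pi$ onto $V$ satisfies
\begin{equation}\label{diag}
\Pi_{\alpha\alpha}<1/2\qquad\text{for all }\alpha .
\end{equation}
Then $\mathfrak h=V^\perp\oplus\operatorname{span}\{Z'_\alpha\}$ is the Lie algebra of a closed torus $H^0$. The manifold $M=G^0/H^0$ is simply connected. It is a principal torus bundle over a product of spaces $\CC P^1$ and $SU(3)/T^2$, and the Lie algebra of the fibre is $\RR^A/V^\perp=V$.

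The isotropy module is the sum of the trivial module $V$ and the root planes. By \eqref{diag}, none of the vectors $Z_\alpha$ and $Z_\alpha\pm Z_\beta$, $\alpha\neq\beta$, lies in $V$. Hence the restrictions of the positive roots to $\mathfrak h$ are non-zero and pairwise distinct up to sign. So a $G^0$-invariant metric consists of a scalar product $h$ on $V$ and a multiple of the negative Killing form on each root plane.

For a factor $SU(2)$ we write this multiple as $1/(2z)$, and put $q=z^2/8$. For a factor $SU(3)$ we write the multiples on the planes $(13)$, $(23)$, $(12)$ as
\[
x_1=\frac1{2z\sqrt{1+t}},\qquad x_2=\frac1{2z\sqrt{1-t}},\qquad x_3=\frac1{3w},
\]
and put $q=z^2/36$. The scalar curvature of $\CC P^1$ is $2z$, and that of $SU(3)/T^2$ is
\[
\frac1{x_1}+\frac1{x_2}+\frac1{x_3}-\frac16\Bigl(\frac{x_1}{x_2x_3}+\frac{x_2}{x_1x_3}+\frac{x_3}{x_1x_2}\Bigr).
\]
The bracket of a Killing-orthonormal basis of a root plane is, modulo $Z'_\alpha$ and up to sign, $Z_\alpha/4$ in $\mathfrak{su}(2)$, and $Z_\alpha/12$, $Z_\alpha/12$, $0$ in $\mathfrak{su}(3)$. The fibres are flat and totally geodesic. So O'Neill's formula \cite[9.37]{Besse} gives
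\begin{equation}\label{Phi}
\Phi=\sum_\alpha\Phi_\alpha-\sum_\alpha q_\alpha\,h(\Pi Z_\alpha,\Pi Z_\alpha)+\log\det h+\const .
\end{equation}
Here $\Phi_\alpha=2z-2\log z$ for $SU(2)$, while for $SU(3)$
\begin{multline*}
\Phi_\alpha=2z\bigl(\sqrt{1+t}+\sqrt{1-t}\bigr)+3w-\frac{2z^2\sqrt{1-t^2}}{9w}-\frac{w}{\sqrt{1-t^2}}\\
-4\log z-2\log w-\log(1-t^2).
\end{multline*}

We use $\xi=\log q$ as a coordinate in place of $z$. For $SU(2)$ write $\Phi_\alpha=\varphi_0(\xi)$. Then
\begin{equation}\label{phi0}
\varphi_0'=z-1,\qquad\varphi_0''=z/2 .
\end{equation}

\begin{lemma}\label{L2}
For $SU(3)$, the variables $t$ and $w$ can be eliminated from $\Phi_\alpha$ along the curve
\[
t=0,\qquad z=\tfrac32\sin\theta,\qquad w=\tfrac12(1+\cos\theta),
\]
when $\theta$ is near $\theta_*=\arctan3$. The resulting function $\varphi(\xi)$ satisfies
\begin{equation}\label{phi}
\varphi'=3\sin\theta+\cos\theta-3 .
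\end{equation}
At the point $\xi_*$ corresponding to $\theta_*$ we have
\[
\varphi'(\xi_*)=\sqrt{10}-3\in(\tfrac18,\tfrac14),\qquad\varphi''(\xi_*)=0,\qquad\varphi'''(\xi_*)<0 .
\]
\end{lemma}

\begin{proof}
The function $\Phi_\alpha$ is even in $t$. At $t=0$ it equals
\[
4z+2w-\frac{2z^2}{9w}-4\log z-2\log w,
\]
whose $w$-derivative is $2w^{-2}(w^2-w+z^2/9)$. This vanishes on the given ellipse. There the second $w$-derivative is $2w^{-2}\cos\theta$, and the coefficient of $t^2$ is
\[
1-\frac z2-\frac w2+\frac{z^2}{9w}=2-\frac z2-\frac{3w}2 .
\]
At $\theta_*$ the latter equals $\frac54-\frac3{\sqrt{10}}>0$. So the Hessian in $(t,w)$ is non-degenerate. Next,
\[
\varphi'=\frac z2\,\frac{\partial\Phi_\alpha}{\partial z}=2z-\frac{2z^2}{9w}-2=2z+2w-4,
\]
which is \eqref{phi}. This function has a non-degenerate maximum at $\theta_*$, and $d\xi/d\theta=2\cot\theta\neq0$ there.
\end{proof}

Fix an open interval $I\ni\xi_*$ on which this elimination is valid. The part of \eqref{Phi} that depends on $h$ is strictly concave. Its maximum is $\const-\log\det(\Pi q|_V)$, where $q=\diag(q_\alpha)$ acts on $\RR^A$. Eliminating $h$ and all $t_\alpha,w_\alpha$, we obtain, up to a constant,
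\begin{equation}\label{F0}
F^0(\xi)=\sum_{G_\alpha=SU(2)}\varphi_0(\xi_\alpha)+\sum_{G_\alpha=SU(3)}\varphi(\xi_\alpha)-\log\det(\Pi q|_V).
\end{equation}

\section{Bundles with a simple spectrum}\label{s3}

Let $n\ge1$, and let $\mathcal B\subset\ZZ^{n+1}\smallsetminus\{0\}$ be a finite set. For $b\in\mathcal B$ put $\ell_b=\sum_{j=0}^nb_j^2q_j$, where $q_j=e^{\xi_j}$. Given \textbf{weights} $p=(p_0,\dots,p_n)$ and $c=(c_b)_{b\in\mathcal B}$, define on $\RR\times I^n$ the function
\begin{equation}\label{F}
F(\xi)=\varphi_0(\xi_0)+\sum_{j=1}^n\varphi(\xi_j)-\sum_{j=0}^np_j\xi_j-\sum_{b\in\mathcal B}c_b\log\ell_b .
\end{equation}
We write $E=\sum p_j+\sum c_b$ and $\kappa=6n+2+E$.

\begin{definition}
A triple $(p,c,\xi)$ is \textbf{admissible} if $\xi$ is a critical point of $F$ and
\[
\tfrac18<p_j<\tfrac14,\qquad c_b>0,\qquad\sum_bc_b<10^{-4},\qquad\sum_{j\ge1}|\varphi''(\xi_j)|<\tfrac1{50}.
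\]
\end{definition}

For such a triple $\varphi_0'(\xi_0)>0$, so that $\varphi_0''(\xi_0)>\frac12$ by \eqref{phi0}.

\begin{proposition}\label{P1}
Let $(p,c,\xi)$ be admissible, with rational weights. Then there are a space $G/H$ with a simple spectrum, with $G^0,H^0$ as in \S\ref{s2}, and an Einstein metric $g\in\MET_1(G,H)$ with the following property. The reduced germ of $\kappa\log\SC$ at $g$, both on $\MET_1(G,H)$ and on $\MET_1(G^0,H^0)$, is the reduced germ of $F$ at $\xi$.
\end{proposition}

\begin{proof}
\emph{The bundle.} Let $l$ be a multiple of $4$ and of the denominators of the weights. Put $\Gamma_0=(\ZZ/l)^r$ with $r$ large, and $L=2|\Gamma_0|$. Lemma~\ref{LA} of the Appendix provides $\Gamma_0$-invariant subspaces of $\RR^{\Gamma_0}$, defined over $\QQ$, of two kinds:
\begin{itemize}
\item pairwise orthogonal subspaces $W_b$ of dimensions $Lc_b$;
\item subspaces $U_j$ of dimensions $Lp_j$, whose sets $X_j$ of complex characters satisfy
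\begin{equation}\label{gap}
|X_j\smallsetminus\psi X_j|\ge L/20\qquad\text{for every character }\psi\ne1\text{ of }\Gamma_0 .
\end{equation}
\end{itemize}
Take $A=\{0,\dots,n\}\times\Gamma_0\times\{\pm1\}$, and call the first component of an index its type. Let $G_\alpha=SU(2)$ for the $L$ indices of type $0$, and $G_\alpha=SU(3)$ for the others. In $\RR^A=\RR^{n+1}\otimes\RR^{\Gamma_0}\otimes\RR^2$ put $V=V'\oplus V''$, where
\[
V'=\bigoplus_j\mathbf e_j\otimes U_j\otimes(1,-1),\qquad V''=\bigoplus_bb\otimes W_b\otimes(1,1).
\]
All these summands are mutually orthogonal. The projector onto an invariant subspace of $\RR^{\Gamma_0}$ has a constant diagonal. Hence $\Pi_{\alpha\alpha}\le p_j+\sum c_b$ for $\alpha$ of type $j$, and \eqref{diag} holds. Note that $\dim M=L\kappa$.

\emph{The spectrum.} The group $\Gamma=\Gamma_0\times\{\pm1\}^{n+1}$ acts on $A$. The factor $\Gamma_0$ acts by translations, and the $j$-th sign acts on the last component of the indices of type $j$. This action is transitive on each type and preserves $V$. Let $\Gamma$ permute the factors of $G^0$ accordingly. Let one more group $\ZZ/2$ act on all factors $SU(3)$ at once, by conjugation with the matrix of the transposition $(12)$. Put
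\[
G=G^0\rtimes(\Gamma\times\ZZ/2),\qquad H=H^0\rtimes(\Gamma\times\ZZ/2).
\]
The root planes are non-trivial and pairwise inequivalent $H^0$-modules. So their $H$-orbits span irreducible, pairwise inequivalent $H$-modules, none of which occurs in $V$. The $\Gamma$-module $V$ has a simple spectrum, because $\RR^{\Gamma_0}$ has one, the $W_b$ are pairwise orthogonal, and the signs distinguish the summands of $V'$ from each other and from $V''$. Thus $G/H$ has a simple spectrum.

\emph{Metrics invariant under $G$.} For these, $t_\alpha=0$, the numbers $z_\alpha$ and $w_\alpha$ depend only on the type, and $h$ is $\Gamma$-invariant. The operator $\Pi q|_V$ is then the scalar $q_j$ on the $j$-th summand of $V'$, and the scalar $\ell_b/|b|^2$ on the $b$-th summand of $V''$. So the restriction of \eqref{F0} to the $\Gamma$-fixed subspace is $LF+\const$. The assertion for $G$ follows from Lemma~\ref{L1}.

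\emph{Metrics invariant under $G^0$.} Let $\mathcal N\subset\RR^A$ consist of the vectors with zero sum on each type. By symmetry, the derivatives of $F^0$ along $\mathcal N$ vanish on the $\Gamma$-fixed subspace. It remains to show that the Hessian of $F^0$ at our point is non-degenerate on $\mathcal N$, since eliminating $\mathcal N$ then gives $LF+\const$ again.

Regard $\eta\in\RR^A$ as a diagonal matrix. The Hessian of $\log\det(\Pi q|_V)$ with respect to $\xi$ is the quadratic form
\[
\tr(P\eta^2)-\tr(P\eta P\eta)=\tfrac12\|[P,\eta]\|^2,
\]
where $P$ is the orthogonal projector onto $q^{1/2}V$ and the norm is the Hilbert--Schmidt norm. We have $P=P'+P''$, where $P'$ projects onto $V'$ and $P''$ onto $q^{1/2}V''$. The diagonal entries of $P'$ are less than $\frac14$, and those of $P''$ are less than $10^{-4}$. Therefore
\[
\tfrac12\|[P',\eta]\|^2\le\tfrac14|\eta|^2,\qquad\tfrac12\|[P'',\eta]\|^2\le10^{-4}|\eta|^2 ,
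\]
and replacing $P$ by $P'$ changes the Hessian by an operator of norm less than $\frac1{50}$.

The form $\frac12\|[P',\eta]\|^2$ is a direct sum over the types. On type $j$ it is diagonalized by the characters of $\Gamma_0\times\{\pm1\}$. The eigenvalue is $p_j$ for a character which is non-trivial on $\{\pm1\}$, and $|X_j\smallsetminus\psi X_j|/L$ for a character $\psi$ of $\Gamma_0$. By \eqref{gap}, its eigenvalues on $\mathcal N$ lie in $[\frac1{20},\frac14]$. So the modified Hessian of $F^0$ on $\mathcal N$ has eigenvalues greater than $\frac12-\frac14$ on type $0$, and less than $\frac1{50}-\frac1{20}$ on the other types. All of them exceed $\frac1{50}$ in absolute value. Hence the true Hessian is non-degenerate on $\mathcal N$.
\end{proof}

\section{Flat critical points}\label{s4}

In this section the weights are real.

\begin{proposition}\label{P2}
Let $m\ge1$ and $N\ge3$. For some $n$, and for
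\[
\mathcal B=\{0,1,\dots,N\}^{n+1}\smallsetminus\{0\},
\]
there is an admissible triple at which the reduced germ of $F$ has $m$ variables and zero $N$-jet.
\end{proposition}

\begin{proof}
\emph{A cubic model.} Let $\mathcal P$ be the space of polynomials in $u=(u_1,\dots,u_m)$ with terms of degrees $2,\dots,N$. Eliminating $s$ from $s^2/2-s^3/6+\lambda s$ near $s=\lambda=0$ gives a function $\zeta(\lambda)$ with
\[
\zeta(0)=0,\qquad\zeta'(\lambda)=1-\sqrt{1+2\lambda}.
\]
All its Taylor coefficients of degree $\ge2$ are non-zero.

Let $\lambda(u)$ run through the linear forms with positive coefficients. The $N$-jets of the functions $\zeta(\lambda(u))$ span $\mathcal P$. Indeed, scaling $\lambda$ separates the degrees, and the $d$-th powers of an open set of linear forms span all forms of degree $d$. Choose forms whose jets give a basis of $\mathcal P$, and list each of them twice, as $\lambda_1,\dots,\lambda_{n-m}$. This defines $n$.

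For real numbers $a_i\neq0$ consider the function of $y=(u,v)\in\RR^n$
\begin{equation}\label{model}
\sum_i\Bigl(\frac{a_i}2v_i^2+a_i^2\lambda_i(u)v_i\Bigr)-\frac16\sum_{j=1}^ny_j^3=\frac12\,y^\top\Omega y-\frac16\sum_{j=1}^ny_j^3 .
\end{equation}
The symmetric matrix $\Omega=\Omega(a)=(\omega_{ij})$ has non-negative off-diagonal entries. The substitution $v_i=a_is_i$ shows that eliminating $v$ gives
\[
R_a(u)=-\frac16\sum_{j=1}^mu_j^3+\sum_ia_i^3\,\zeta(\lambda_i(u)).
\]
Since every form is listed twice, there is a point $a^*$ with all $a_i^*\ne0$ at which the $N$-jet of $R_a$ vanishes. The map sending $a$ to this jet is a submersion into $\mathcal P$ at $a^*$.

\emph{The model is a limit of functions $F$.} Put $\beta=-\varphi'''(\xi_*)>0$. For $a$ near $a^*$ and small $\delta>0$, set
\[
\xi_j^0=\xi_*-\delta\sum_{i=1}^n\omega_{ij},\qquad c_{\mathbf e_i+\mathbf e_j}=4\beta\delta\,\omega_{ij}\qquad(1\le i,j\le n,\ i\neq j),
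\]
and let all other $c_b$ be zero. Define $\xi_0^0$ by $\varphi_0'(\xi_0^0)=\frac16$, and define the $p_j$ by the condition that $\xi^0$ is a critical point of $F$. The variable $\xi_0$ is not coupled to the others, and we keep it equal to $\xi_0^0$ for the moment.

We have $\varphi''(\xi_j^0)=\beta\delta\sum_i\omega_{ij}+O(\delta^2)$. At a point with $\xi_i=\xi_j$, the Hessian of $\log(q_i+q_j)$ is $\frac14(d\xi_i-d\xi_j)^2$. Hence
\begin{multline*}
\frac{F(\xi^0+\delta y)-F(\xi^0)}{\beta\delta^3}
=\frac12\sum_j\Bigl(\sum_i\omega_{ij}\Bigr)y_j^2-\frac16\sum_jy_j^3\\
-\frac12\sum_{i<j}\omega_{ij}(y_i-y_j)^2+O(\delta).
\end{multline*}
The left side is analytic in $(a,\delta,y)$, also at $\delta=0$, where it equals \eqref{model}. Eliminate $v$ and take the $N$-jet in $u$. This gives an analytic map $(a,\delta)\mapsto\mathcal P$. By the implicit function theorem, for every small $\delta>0$ it has a zero $a(\delta)$ near $a^*$, and it is a submersion in $a$ there. As $\delta\to0$ we have
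\[
p_0=\tfrac16,\qquad p_j\to\sqrt{10}-3,\qquad\varphi''(\xi_j^0)\to0\quad(j\ge1),\qquad c_b\to0 .
\]
Fix $\delta$ so small that all conditions of admissibility hold, except $c_b>0$.

\emph{Positive weights.} Add a number $\sigma$ to every $c_b$, $b\in\mathcal B$, and again define the $p_j$ so that $\xi^0$ is critical. Eliminate $v$ and $\xi_0$; this is possible for small $\sigma$, because $\varphi_0''\ne0$. The $N$-jet of the result is an analytic function of $(a,\sigma)$ with values in $\mathcal P$. It vanishes at $(a(\delta),0)$ and is a submersion in $a$ there. So it has zeros with arbitrarily small $\sigma>0$ and $a$ near $a(\delta)$. These give the required triple.
\end{proof}

\section{Rational weights and proofs of Theorems \ref{T1} and \ref{T2}}\label{s5}

Let the coefficients of $f$ lie in a number field $K=\QQ(\vartheta)\subset\RR$ of degree $D$. Let $\vartheta_1=\vartheta,\vartheta_2,\dots,\vartheta_D\in\CC$ be the conjugates of $\vartheta$, and $f_1=f,f_2,\dots,f_D$ the corresponding conjugates of $f$. Put
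\[
C=D(k+1),\qquad N=C+k,
\]
and take a triple $(p,c,\xi^0)$ given by Proposition~\ref{P2}. Rational weights will produce $f$ at one point only if they produce the $f_\iota$ at the conjugate points. We therefore place all these points close to $\xi^0$, where $F$ is flat.

The derivative of $F$ along the vector $(1,\dots,1)$ is
\[
\varphi_0'(\xi_0)+\sum_{j\ge1}\varphi'(\xi_j)-E .
\]
The second derivative along this vector is positive, by admissibility. So we can eliminate one variable by restricting $F$ to the hypersurface $\Sigma_E$ where the first derivative vanishes. This hypersurface depends on the weights only through $E$.

The functions $\tau_j=\tan(\theta_j/2)$, $1\le j\le n$, are coordinates on $\Sigma_E$. By \eqref{phi0}, on $\Sigma_E$ we have $z_0=1+E-\sum_{j\ge1}\varphi'(\xi_j)$. Together with Lemma~\ref{L2}, this shows that all $q_j$, $\varphi'(\xi_j)$ and $\varphi_0'(\xi_0)$ are rational functions of $(\tau,E)$ over $\QQ$. Consequently:
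\begin{itemize}
\item[$(*)$] if $E$ and $p$ are rational, the differential of $F|_{\Sigma_E}$ is an affine function of $c$, whose coefficients are rational $1$-forms in $\tau$ defined over $\QQ$.
\end{itemize}

\begin{lemma}\label{L3}
Every $N$-jet of a function on $\Sigma_E$ at $\xi^0$ is, modulo constants, the jet of a sum $\sum\gamma_b\log\ell_b$ with $\sum\gamma_b=0$.
\end{lemma}

\begin{proof}
Let $q^0$ be the value of $q$ at $\xi^0$. Since $\Sigma_E$ is transversal to $(1,\dots,1)$, the functions $s_j=q_jq_0^0/(q_0q_j^0)-1$, $1\le j\le n$, are local coordinates on it. With $\pi_{bj}=b_j^2q_j^0/\ell_b(q^0)$ we have
\[
\log\ell_b=\const+\log q_0+\log\Bigl(1+\sum_{j\ge1}\pi_{bj}s_j\Bigr).
\]
The coefficient of a monomial $s^\nu$, $|\nu|\ge1$, in the last term is a non-zero multiple of $\pi_b^\nu$. So it suffices to show that the functions $b\mapsto\pi_b^\nu$, $0\le|\nu|\le N$, are linearly independent on $\mathcal B$. A relation between them would give a non-zero form of degree $N$ in $n+1$ variables, vanishing on the grid $\prod_j\{0,q_j^0,4q_j^0,\dots,N^2q_j^0\}$. This is impossible, since the grid has $N+1$ points on each axis.
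\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
By Proposition~\ref{P2} and facts (1), (2) of \S\ref{s1}, there is a local parametrization $\tau=\Lambda(x)$ of $\Sigma_E$, with $x=(u,v)\in\RR^m\times\RR^{n-m}$ and $x=0$ corresponding to $\xi^0$, such that
\begin{equation}\label{flat}
F\circ\Lambda=\const+Q(v)+O(|x|^{N+1}),\qquad Q(v)=\sum\pm v_i^2 .
\end{equation}
We may replace $\Lambda$ by its Taylor polynomial of degree $N$. The functions $F\circ\Lambda$ and $\log\ell_b\circ\Lambda$ extend holomorphically to a neighbourhood of $0$ in $\CC^n$.

\emph{Interpolation.} For a small rational $\rho>0$ consider the points
\[
x^{(\iota)}=(u^{(\iota)},0),\qquad u^{(\iota)}=(\rho\vartheta_\iota,0,\dots,0),\qquad\iota=1,\dots,D.
\]
Let $\mathcal J$ be the real vector space of collections of holomorphic $k$-jets modulo constants, one at each $x^{(\iota)}$, compatible with complex conjugation. We norm it by the largest Taylor coefficient. Let $T_\rho$ send a real vector $\gamma$ with $\sum\gamma_b=0$ to the collection of jets of $\sum\gamma_b\log\ell_b\circ\Lambda$. We claim that for small $\rho$ the map $T_\rho$ has a right inverse of norm $O(\rho^{-C})$.

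Take an element of $\mathcal J$ of norm $1$. Apply Hermite interpolation in the variable $u_1/\rho$ to the coefficient of each monomial in the other variables. This represents the element by a real polynomial of degree less than $C+k=N$, with coefficients $O(\rho^{-C})$. By Lemma~\ref{L3}, there is $\gamma=O(\rho^{-C})$ for which $\sum\gamma_b\log\ell_b\circ\Lambda$ has the same $N$-jet at $0$ as this polynomial, modulo constants. The difference of the two functions has $k$-jets of size $O(\rho^{N+1-k-C})=O(\rho)$ at the points $x^{(\iota)}$. The choices can be made linearly. So $T_\rho$ has a right inverse up to an error of norm $O(\rho)$, and the claim follows.

By \eqref{flat}, the jets of $F\circ\Lambda-Q$ form an element of $\mathcal J$ of norm $O(\rho^{C+1})$. We can therefore change $c$ by $O(\rho)$, keeping $\sum c_b$ fixed, so that $F\circ\Lambda$ has the same $k$-jet as $Q$, modulo constants, at each $x^{(\iota)}$. Fix $\rho$ so small that the inequalities in the definition of admissibility hold for the new weights and the point $x^{(1)}$.

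\emph{Rationality.} Perturb $E$, $p$ and the coefficients of $\Lambda$ to rational values, and take a small rational $\varepsilon>0$. Consider the following system of linear equations for $c$:
\begin{equation}\label{system}
\begin{gathered}
\sum c_b=E-\sum p_j,\\
F\circ\Lambda\equiv Q(v)+\kappa\log\bigl(1+\varepsilon f_\iota(u-u^{(\iota)})\bigr)\quad\text{at }x^{(\iota)},\qquad\iota=1,\dots,D .
\end{gathered}
\end{equation}
The sign $\equiv$ means that the Taylor coefficients of degrees $1,\dots,k$ agree. Before the perturbation, and with $\varepsilon=0$, the system has the solution just found. Its linear part is then surjective onto $\RR\oplus\mathcal J$, because $T_\rho$ is surjective. So for a small perturbation it has a real solution close to that one.

By $(*)$, the equations at $x^{(1)}$ have coefficients in $K$, and the equations at $x^{(\iota)}$ are their conjugates. Expand each equation at $x^{(1)}$ in the basis $1,\vartheta,\dots,\vartheta^{D-1}$ of $K$. The Vandermonde matrix of the $\vartheta_\iota$ is invertible, so \eqref{system} is equivalent to the resulting system with rational coefficients. Hence rational solutions are dense among the real ones. Choose one that is close enough to preserve the inequalities.

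The point of $\Sigma_E$ corresponding to $x^{(1)}$ is now a critical point of $F$, and we have an admissible triple with rational weights. By \eqref{system}, its reduced germ is $\kappa\log(1+\varepsilon f(u))+O(|u|^{k+1})$. Proposition~\ref{P1} gives an Einstein metric $g$ at which the reduced germ of $\log\SC$ is $\log(1+\varepsilon f(u))+O(|u|^{k+1})$, both for $G$ and for $G^0$. Elimination commutes with composition with the exponential function, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The implication (c)$\Rightarrow$(b) follows from Theorem~\ref{T1} with large $k$ and fact (3) of \S\ref{s1}. The implication (b)$\Rightarrow$(a) is trivial.

Assume (a), and embed $G$ in an orthogonal group. Then $G$ and $H$ are real algebraic subgroups. The pairs of nested subgroups given by equations of bounded degree form a family which is semialgebraic over $\QQ$, and so is the relation of conjugacy on it. A compact Lie group has only countably many conjugacy classes of closed subgroups \cite[\S1.7]{Palais}, so this relation has countably many classes. By definable choice \cite[Ch.~6]{vdD}, it has a set of representatives which is semialgebraic over $\QQ$. Being countable, this set is finite and consists of algebraic points. Thus we may assume that $G$ and $H$ are defined over the field of real algebraic numbers.

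Then $\MET$, the hypersurface $\{\det g=1\}$ and the rational function $\SC$ are defined over this field. The hypersurface is a dilate of $\MET_1$, and dilation multiplies $\SC$ by a positive constant. A critical point of finite multiplicity is isolated, so it has algebraic coordinates. The reduced germ therefore has algebraic Taylor coefficients in suitable coordinates. Now (c) follows from fact (3).
\end{proof}

\section{First application}\label{s6}

An \textbf{invariant infinitesimal Einstein deformation} of $g\in\mathcal E_1$ is a vector in the kernel of the Hessian of $\SC$ on $\MET_1$. On the spaces of \S\ref{s2} it is a transverse traceless tensor, hence an essential deformation in the sense of \cite{Koiso}. Indeed, its divergence is an invariant $1$-form orthogonal to all Killing fields, and every invariant vector field is a Killing field tangent to the torus fibres.

Such a vector is \textbf{integrable to order $k$} if it is the initial velocity of a curve $g_s$ of metrics of volume $1$ with $\ric^0(g_s)=O(s^{k+1})$.

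\begin{corollary}\label{C1}
For all $m,k\ge1$ there are a space $G/H$ with a simple spectrum and an isolated point $g\in\mathcal E_1$ with the following properties. The invariant infinitesimal Einstein deformations of $g$ form a space of dimension $m$. All of them are integrable to order $k$ through $G$-invariant metrics. No non-zero one is integrable to order $k+1$ through $G^0$-invariant metrics.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{T1} to $f=\sum u_i^{k+2}$, with a remainder of high order. On either space of metrics we obtain coordinates in which
\[
\SC=\SC(g)+\sum u_i^{k+2}+\sum\pm v_i^2 .
\]
The kernel of the Hessian is $\{v=0\}$. Along a line in this subspace, $d\SC=O(s^{k+1})$. Along any curve whose initial velocity has a component $\dot u_i\ne0$, the derivative $\partial\SC/\partial u_i$ has order exactly $k+1$.
\end{proof}

So there is no integer $k$ such that, on all spaces with a simple spectrum, every non-zero invariant deformation is obstructed by order $k$. A proof of the finiteness conjecture cannot rest on such a bound.

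\begin{remark}
At a point given by Theorem~\ref{T2}, the local algebra of the algebraic Einstein equation of \cite{Graev} is the Milnor algebra $\CC\{u\}/(\partial f/\partial u_1,\dots,\partial f/\partial u_m)$. For example, the metric of Corollary~\ref{C1} is a single positive definite solution which contributes $(k+1)^m$ to the number of isolated complex solutions.
\end{remark}

\section{Second application}\label{s7}

On $\MET_1$ the normalized Ricci flow is $\dot g=-2\ric^0=2\operatorname{grad}\SC$. Polynomial upper bounds for the rate of convergence of the Ricci flow to an Einstein metric come from \L ojasiewicz inequalities, with an exponent depending on the metric; see, for example, \cite{Kr}. For the Yamabe flow, slow convergence was exhibited in \cite{CCR}. For the Ricci flow we obtain every rate $t^{-1/k}$. We write $\asymp$ for equality up to a factor between two positive constants.

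\begin{corollary}
For every $k\ge1$ there is a solution $g(t)$, $t\ge1$, of the normalized Ricci flow on a closed simply connected manifold, which converges to an Einstein metric $g$ of positive scalar curvature and satisfies
\[
\|g(t)-g\|\asymp t^{-1/k},\qquad|\ric^0(g(t))|\asymp\bigl(\SC(g)-\SC(g(t))\bigr)^{1-\frac1{k+2}} .
\]
In particular, no exponent less than $1$ works in the \L ojasiewicz inequality for the Einstein--Hilbert functional at all positive Einstein metrics.
\end{corollary}

\begin{proof}
Choose a space on which, in suitable coordinates, $\SC=\SC(g)-u^{k+2}+\sum\pm v_i^2$ with $u\in\RR$. The linearized flow at $g$ has real eigenvalues, and its kernel is the $u$-axis. By the centre manifold theorem \cite{Carr}, there is a locally invariant $C^2$ curve $v=v(u)$ tangent to this axis. Along it,
\[
\operatorname{grad}\SC=\lambda(u)\,Y,\qquad Y=\partial_u+\sum v_i'(u)\,\partial_{v_i}.
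\]
Taking the scalar product with $\partial_u$ gives $-\lambda\asymp u^{k+1}$ for small $u>0$. Taking it with $\partial_{v_i}$ then gives $v=O(u^{k+1})$.

On this curve the flow is $\dot u=2\lambda(u)$. Hence a solution starting at a small $u>0$ satisfies $u\asymp t^{-1/k}$. Along it we have $\|g(t)-g\|\asymp u$, $|\ric^0|\asymp u^{k+1}$ and $\SC(g)-\SC(g(t))\asymp u^{k+2}$.
\end{proof}

\section*{Appendix. Rational sets of characters}

Let $\Gamma_0=(\ZZ/l)^r$, where $l\ge4$ is even, and put $\gamma=l^r$. Call a set of complex characters of $\Gamma_0$ \textbf{rational} if it is stable under the maps $\chi\mapsto\chi^a$ with $\gcd(a,l)=1$. Such a set spans the complexification of an invariant subspace of $\RR^{\Gamma_0}$ defined over $\QQ$. Disjoint sets give orthogonal subspaces.

\begin{lemma}\label{LA}
Fix $l$ and an integer $s\geq1$. For all sufficiently large $r$ the following hold.
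\begin{itemize}
\item[(a)] Any $s$ non-negative integers with sum at most $\gamma/2$ are the cardinalities of $s$ disjoint rational sets.
\item[(b)] For every integer $\nu\in[\gamma/4,\gamma/2]$ there is a rational set $X$ with $|X|=\nu$ and $|X\smallsetminus\psi X|\ge\gamma/10$ for all characters $\psi\neq1$.
\end{itemize}
\end{lemma}

\begin{proof}
The orbits of the maps $\chi\mapsto\chi^a$ have fewer than $l$ elements. Exactly $2^r$ of them consist of one point, and $2^r=o(\gamma)$. We call the other orbits long.

(a) Using long orbits, approach each of the given integers from below to within $l$. Then complete the sets by at most $sl\le2^r$ one-point orbits.

(b) Include each long orbit in $X$ independently, with probability $\nu/\gamma$. Fix $\psi\ne1$. If $\chi$ and $\psi^{-1}\chi$ lie in the same orbit, then $\chi^{1-a}=\psi$ for some $a\not\equiv1\pmod l$. There are at most $l\,(l/2)^r=o(\gamma)$ such characters $\chi$. So, for all but $o(\gamma)$ characters $\chi$, the probability that $\chi\in X\smallsetminus\psi X$ is $(\nu/\gamma)(1-\nu/\gamma)\ge3/16$. The expectation of $|X|$ is $\nu+o(\gamma)$.

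Changing the choice for one orbit changes $|X|$ and $|X\smallsetminus\psi X|$ by at most $2l$, and there are at most $\gamma$ orbits. By the bounded differences inequality \cite{McD}, each of these $\gamma$ random variables deviates from its mean by more than $\gamma^{2/3}$ with probability at most $2\exp(-\gamma^{1/3}/(2l^2))$. For large $r$ there is therefore a choice with no such deviation.

Add or remove long orbits until $\nu-l<|X|\le\nu$, and complete $X$ by one-point orbits. This changes $o(\gamma)$ elements. Hence $|X\smallsetminus\psi X|\ge(3/16-o(1))\gamma$, uniformly in $\psi\ne1$ and $\nu$.
\end{proof}

\end{document}
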